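# Distortions Vanish in Dynamic Screening at Every Discount Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** I study a monopolist who commits to a long-term contract with a buyer whose private values follow a Markov process. A central prediction of dynamic mechanism design is that the optimal contract becomes efficient over time. This has been established when local incentive constraints suffice, and otherwise when the players are patient enough. I prove it for every discount factor, with all incentive constraints imposed. With finitely many types and full-support transitions, every optimal contract becomes exactly efficient after a random time with a geometric tail. With an interval of types and a smooth, positive, strictly FOSD-ordered transition density, the expected surplus loss falls geometrically. The same holds for several goods when costs are quadratic and impulse responses contract in mean square. Ergodicity alone is not enough: I give a four-state chain that forgets its state in two periods and whose optimal contract is distorted forever.

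## 1 Introduction

Suppliers of energy, computing and insurance write long contracts with customers whose needs are private and persistent. To limit information rents, a supplier distorts the quantities it sells. Do these distortions last? The standard answer is no. They exist to extract what the buyer knew at signing, and that knowledge goes stale.

This answer comes from the first-order approach, which keeps only local incentive constraints. Battaglini and Lamba (2019) show that the approach generically fails when interactions are frequent. Garrett, Pavan and Toikka (2018) work with the full program and recover convergence to efficiency, provided the players are sufficiently patient. This leaves the general question open. When global constraints bind, a distortion today may be supported by larger distortions tomorrow, and an impatient seller has little reason to avoid them.

I show that patience is not needed. Theorem 1 covers finitely many types, with arbitrary preferences and any number of goods. Theorem 2 covers the standard model with an interval of types, and Theorem 3 covers a continuum of multidimensional types. Proposition 1 shows that full support cannot be weakened to ergodicity.

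The argument has a parallel in *frontloading surplus extraction*, the idea behind Gao's (2025) solution of two-period multidimensional screening. Rents for information the buyer does not yet have can be collected in advance. Gao does this at the contracting date. I do it after every history, in its most extreme form: the seller charges a lump sum and then supplies at cost forever. I call this a *buyout*. After any history, some type can be given a buyout without changing the utility of any type. An optimal contract must therefore already treat that type efficiently.

With a continuum of types, that type has probability zero. I then follow the Lagrange multiplier on the buyer's promised utilities and show three things. Large multipliers shrink on average. Bounded multipliers become small with a probability bounded away from zero. Small multipliers also shrink on average. The last step moves information rents from utilities onto allocations by integration by parts; for several goods, it uses Gao's vector field.

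Section 2 reviews the literature and Section 3 gives the model. Section 4 states the main results and the steps of their proofs. Section 5 drops full support, Section 6 treats several goods, and Section 7 lists what remains open. Omitted proofs are in Appendix A.

### 1.1 Illustrative Example

Suppose that after some history the buyer has three possible types. A free buyout would be worth $(10,16,30)$ to them, and the existing contract gives them $(1,4,22)$. They would pay at most $(9,12,8)$ to switch.

Replace the second type's continuation with a buyout priced at $12$. This option gives utilities $(-2,4,18)$. The second type is indifferent and the other two do not want it. Utilities remain $(1,4,22)$, so no earlier incentive constraint changes. The seller keeps all the surplus that the second type's old continuation destroyed.

Which type plays this role depends on the history, and it need not be the highest. With full support, however, the buyer has a fresh chance of being that type in every period.

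## 2 Related Literature

Dynamic screening begins with Baron and Besanko (1984) and Besanko (1985), and sequential screening with Courty and Li (2000). Battaglini (2005) solves the two-type Markov model, where the contract becomes efficient at the first high report. Pavan, Segal and Toikka (2014) express distortions through impulse responses when the first-order approach is valid. Eső and Szentes (2007, 2017) show that later information earns no rents. Bergemann and Välimäki (2019) survey the field.

The closest paper is Garrett, Pavan and Toikka (2018), described above. They also study expected wedges, in which upward and downward distortions can cancel. I borrow their device of mixing a contract with an efficient one to create slack. I know of no earlier convergence result that allows arbitrary discounting and persistence without the first-order approach.

Several other ingredients are known. That the most profitable type is undistorted in static problems goes back to Guesnerie and Seade (1982) and Brito, Hamilton, Slutsky and Stiglitz (1990). Promised utility vectors are the state variable of Fernandes and Phelan (2000), and multipliers that of Marcet and Marimon (2019). Reading multipliers as flows between types follows Rochet and Choné (1998) and Cai, Devanur and Weinberg (2021). The final Lyapunov argument is modeled on Hairer and Mattingly (2011). In Gao (2025), the pointwise maximizer of virtual surplus is implementable. Here it need not be, and it serves only as an upper bound.

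## 3 Model

Dates are $t=0,1,\dots$ and both players discount by $\delta\in(0,1)$. The buyer's type $\theta_t\in\Theta$ is a Markov chain with initial distribution $\pi_0$. Write $P_\theta\varphi=\mathbb E[\varphi(\theta_{t+1})\mid\theta_t=\theta]$, and write $P\varphi$ for this function of $\theta$. An allocation $q$ lies in a compact metric space $Q$. With payment $p$, the buyer receives $u(\theta,q)-p$ and the seller receives $p-c(q)$, where $u$ and $c$ are continuous. Let

$$s^*(\theta)=\max_q\{u(\theta,q)-c(q)\},\qquad \ell(\theta,q)=s^*(\theta)-u(\theta,q)+c(q),$$

and let $q^*(\theta)$ be a maximizer. I call $\ell\ge0$ the *loss*.

A *contract* consists of Borel functions $q_t,p_t$ of the reports up to $t$, with uniformly bounded payments, such that truth-telling is optimal after every history of reports. It is *optimal* if it maximizes expected profit subject to giving every type in the support of $\pi_0$ nonnegative utility at date 0. Participation constraints at later dates would not change the optimal allocations, since a refundable deposit can meet them.

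### 3.1 Sufficient Assumptions

I use either A1, or A2 and A3 together.

**A1. Finite Types.** $\Theta$ is finite and every transition has probability at least $\underline p>0$.

**A2. Smooth Types.** $\Theta,Q\subset\mathbb R^n$ are compact and convex with nonempty interiors, and $u(\theta,q)=\theta\cdot q$. The cost is three times continuously differentiable with positive definite Hessian, and $q^*(\theta)$ is interior to $Q$ for all $\theta$. Transitions have a strictly positive density $f(y|\theta)$ that is twice continuously differentiable on $\Theta\times\Theta$.

**A3. Ordered Transitions.** $n=1$, and the distribution function satisfies $\partial_\theta F(y|\theta)<0$ for all $\theta$ and all interior $y$.

Nothing is assumed about $\pi_0$, hazard rates or virtual values.

### 3.2 Examples Satisfying the Assumptions

**Example 1: Discrete Demand for Many Goods.** Let $Q$ be the lotteries over bundles, and let each of finitely many types be an arbitrary valuation of bundles. Any transition matrix with positive entries satisfies A1.

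**Example 2: Truncated Autoregression.** On an interval, let $f(y|\theta)$ be proportional to $e^{\beta\theta y}h(y)$, with $\beta>0$ and $h$ smooth and positive. The conditions on $f$ in A2 and A3 hold. This includes every truncated Gaussian autoregression with positive slope, however persistent.

## 4 Frontloading and Renewal

**Theorem 1 (Efficiency in Finite Time).** *Under A1, for every $\delta\in(0,1)$, an optimal contract exists. Every optimal contract has a stopping time $T$ with $\Pr(T>t)\le(1-\underline p)^t$ such that $\ell(\theta_t,q_t)=0$ for all $t\ge T$, almost surely.*

**Theorem 2 (Vanishing Distortions).** *Under A2 and A3, for every $\delta\in(0,1)$, an optimal contract exists. There are $C<\infty$ and $\gamma<1$, independent of $\pi_0$, such that every optimal contract satisfies*

$$\mathbb E[\ell(\theta_t,q_t)]\le C\gamma^t\quad\text{for all }t.$$

*In particular, $q_t-q^*(\theta_t)\to0$ almost surely.*

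The rate in Theorem 1 cannot be improved. It is attained in Battaglini's (2005) model when the move from low to high is the least likely transition.

The first step is to rewrite the problem in terms of buyouts. Let $S(\theta)=s^*(\theta)+\delta P_\theta S$ be the discounted efficient surplus. Let $w_t(h,\theta)$ be the continuation utility of type $\theta$ after past reports $h$. Then

$$g_t(h,\theta)=S(\theta)-w_t(h,\theta)$$

is the most this type would pay to switch to a buyout.

**Lemma 1 (Frontloading).** *Borel functions $(q_t,g_t)$, with the $g_t$ uniformly bounded, come from a contract if and only if, for all $t,h,\theta$,*

$$y\mapsto \ell(y,q_t(h,\theta))+\delta P_y\,g_{t+1}(h,\theta,\cdot)-g_t(h,y)\quad\text{is minimized at }y=\theta.\tag{1}$$

*Profit equals $\mathbb E[g_0]-\sum_t\delta^t\mathbb E[\ell(\theta_t,q_t)]$, and participation means $g_0\le S$ on the support of $\pi_0$.*

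Adding a constant to $g_{t+1}(h,\theta,\cdot)$ affects neither (1) nor profit, because the seller can collect it one period earlier. A buyout has $q_t=q^*(\theta_t)$ and constant $g_t$.

*Proof of Theorem 1.* Existence is shown in the Appendix. Fix an optimal contract and a history $h$ of $t\ge1$ reports with positive probability. Let $\theta^\dagger(h)$ maximize $g_t(h,\cdot)$. Replace everything from the report $(h,\theta^\dagger)$ onward with a buyout, leaving $g_t(h,\cdot)$ unchanged.

Up to a constant, the function in (1) for this report becomes $\ell(y,q^*(\theta^\dagger))-g_t(h,y)$. Both terms are minimized at $\theta^\dagger$, so (1) holds. It also holds within the buyout, and all other constraints are untouched. Profit rises by the expected discounted loss that followed $(h,\theta^\dagger)$, so that loss was zero.

Let $T$ be the first $t\ge1$ with $\theta_t=\theta^\dagger(\theta_0,\dots,\theta_{t-1})$. This event has conditional probability at least $\underline p$ at each date. ∎

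For the rest of this section assume A2. The letter $C$ denotes constants that depend only on $(\Theta,Q,c,f,\delta)$.

The second step is to make the problem recursive. For a contract $M$, write $g^M$ for its $g_0$ and $\ell^M(\theta)$ for its expected discounted loss given $\theta_0=\theta$. An *offer* $x=(q,M')$ is an allocation and a continuation contract. Define

$$G_x(y)=\ell(y,q)+\delta P_yg^{M'},\qquad \ell_x(\theta)=\ell(\theta,q)+\delta P_\theta\ell^{M'}.$$

A contract is then a function $g$ and a Borel menu $x_\theta=(q(\theta),M_\theta)$ such that $G_\theta-g$ is minimized at $\theta$, where $G_\theta=G_{x_\theta}$. Let $4\kappa>0$ be a lower bound on the eigenvalues of $\nabla^2s^*$. The contract has *slack at* $\theta$ if $G_\theta-g-\kappa|\cdot-\theta|^2$ is also minimized at $\theta$. A buyout has slack everywhere.

Given a probability $\pi$ and a finite signed measure $\lambda$ of total mass zero, *problem* $(\pi,\lambda)$ is to maximize

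$$\operatorname{val}(M)=\langle\lambda,g^M\rangle-\int\ell^M d\pi$$

over all contracts. A *state* is a pair $(z,\lambda)$, where $z\in\Theta$ and $\lambda$ is a continuous function with integral zero and sup norm $\|\lambda\|$. It stands for the problem with density $f(\cdot|z)$ and measure $\lambda(y)\,dy$. Its value is $\Phi(z,\lambda)$.

**Lemma 2 (Multipliers).** *Let $M=(g,(x_\theta))$ solve problem $(\pi,\lambda)$. There is a weak\* measurable, integrable family of continuous linear functionals $L_\theta$ on $\mathcal C^2(\Theta)$ with the following properties. Put $b(\theta)=L_\theta(\mathrm{id})\in\mathbb R^n$ and $a(\theta)=L_\theta|\cdot-\theta|^2$.*

*(a) For $\pi$-almost every $\theta$, $a\ge0$ and $|L_\theta\varphi-b\cdot\nabla\varphi(\theta)|\le\frac a2\|\nabla^2\varphi\|$ for all $\varphi$.*

*(b) For $\pi$-almost every $\theta$ and every offer $x$,*

$$\Delta_\theta(x):=[L_\theta G_\theta-\ell_{x_\theta}(\theta)]-[L_\theta G_x-\ell_x(\theta)]\ge0.$$

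*(c) If a contract $\tilde M=(\tilde g,(\tilde x_\theta))$ has slack on a Borel set $B$, then*

$$\int L_\theta(G_\theta-\tilde G_\theta)\,d\pi+\kappa\int_Ba\,d\pi\le\langle\lambda,g-\tilde g\rangle.\tag{2}$$

*Equivalently,*

$$\int\Delta_\theta(\tilde x_\theta)\,d\pi+\kappa\int_Ba\,d\pi\le\operatorname{val}(M)-\operatorname{val}(\tilde M).\tag{3}$$

The functional $L_\theta$ aggregates the constraints that stop other types from reporting $\theta$. The first-order approach corresponds to $a=0$.

Define $\lambda_\theta(y)=L_\theta[f(y|\cdot)]$. This is continuous in $y$ and has integral $L_\theta1=0$. Since $L_\theta(Pg)=\langle\lambda_\theta,g\rangle$, part (b) implies that **the continuation $M_\theta$ solves the problem at state $(\theta,\lambda_\theta)$**. For a function $W$ of the state, let

$$\mathcal TW=\int W(\theta,\lambda_\theta)f(\theta|z)\,d\theta.$$

The third step is to control this law of motion. The next three lemmas hold at every state, for any solution and any multipliers from Lemma 2.

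**Lemma 3 (Large Multipliers Shrink).** *There are $\gamma_1<1$ and a continuous function $W$ of the state with $\|\lambda\|\le W\le C\|\lambda\|$ and $\mathcal TW\le\gamma_1W+C$.*

**Lemma 4 (Renewal).** *For all $A,r>0$ there is $p>0$ such that, whenever $\|\lambda\|\le A$, we have $\|\lambda_\theta\|\le r$ with probability at least $p$.*

**Lemma 5 (Small Multipliers Shrink).** *Under A3, there are $\gamma_2<1$, $r_0>0$ and a continuous function $Y$ of the state with $\|\lambda\|/C\le Y\le C\|\lambda\|$, such that $\mathcal TY\le\gamma_2Y$ whenever $Y\le r_0$.*

Lemma 3 holds because a buyout far in the future barely affects utilities today. Lemma 4 is a quantitative form of Theorem 1. Lemma 5 is the delicate step, because global constraints can still bind after rare future histories. Together the three lemmas give a function of the state that bounds the loss and contracts in expectation.

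## 5 Robustness to Violations of Full Support

One might expect distortions to vanish whenever the initial type stops predicting the current one. They need not.

Let $u=\theta q$, $c(q)=q^2/2$, $Q=[0,4]$ and $\epsilon=(1-\delta)/10$. The type is $\theta_t=m_t+\epsilon\sigma_t$, with $m_t\in\{2,3\}$ and $\sigma_t\in\{-1,1\}$. Initially $m_0=2$ and $\sigma_0$ is uniform. Afterward the $m_t$ are independent and uniform, and the sign $\sigma_t$ flips exactly when $m_t=3$. Every two-step transition has probability $1/4$, so $\theta_{t+2}$ is independent of $\theta_t$.

**Proposition 1 (Permanent Distortions).** *For every $\delta\in(0,1)$, this environment has an optimal contract, and every optimal contract satisfies $\mathbb E[\ell(\theta_t,q_t)]=\epsilon^2$ for all $t$.*

The buyer can report the wrong sign forever without contradicting the transition rule. The initial information therefore stays valuable even though it predicts nothing two periods ahead.

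## 6 Extension: Several Goods

Lemmas 2–4 hold for every $n$. For several goods, I replace the order in A3 with a condition on the vector field used by Gao (2025).

**A4. Contracting Impulse Responses.** The cost is $c(q)=|q|^2/2$. There are $\alpha\in(0,1)$ and a Borel matrix field $\mathbf V(y,\theta)$ such that, for all $\theta$, all $\zeta\in\mathbb R^n$ and all Lipschitz $\varphi$,

$$\zeta\cdot\nabla P\varphi(\theta)=\int(\mathbf V\zeta)\cdot\nabla\varphi(y)\,f(y|\theta)\,dy,\qquad\int|\mathbf V\zeta|^2f(y|\theta)\,dy\le\alpha^2|\zeta|^2.$$

The first condition is the weak form of the continuity equation $\zeta\cdot\nabla_\theta f+\nabla_y\cdot(f\mathbf V\zeta)=0$, with no flux through the boundary. Suppose $\Theta$ is a box and the copula of $f(\cdot|\theta)$ does not depend on $\theta$, which is Gao's *invariant dependencies*. Then the equation is solved by

$$\mathbf V^{ij}=-\frac{\partial_{\theta^j}F^i(y^i|\theta)}{f^i(y^i|\theta)},$$

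where $F^i$ and $f^i$ describe the marginals. In that case the bound in A4 involves only the marginals, and no monotonicity is required.

**Theorem 3 (Several Goods).** *The conclusions of Theorem 2 hold under A2 and A4.*

## 7 Discussion

In each of these settings, the optimal contract becomes efficient whatever the discount factor and whichever constraints bind. The proofs never solve for the contract.

Three questions remain. First, I do not settle the case of a continuum of types satisfying neither A3 nor A4. Lemmas 3 and 4 still apply there, but small multipliers may grow. Second, the rate in Theorems 2 and 3 depends on $\delta$, unlike the rate in Theorem 1, and I do not claim it is sharp. Third, with several buyers a buyout of one affects the others, so auctions need a further argument.

## Appendix A: Omitted Proofs

### PROOF OF LEMMA 1

A type $y$ who reports $\theta$ once and is truthful afterward receives

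$$S(y)-\big[\ell(y,q_t)+p_t-c(q_t)+\delta P_yg_{t+1}(h,\theta,\cdot)\big].$$

This must be at most $S(y)-g_t(h,y)$, with equality at $y=\theta$. That gives (1).

Conversely, given (1), define $p_t$ by the equality. Boundedness implies that $S-g_t$ is the continuation utility from truth-telling, and the one-shot deviation principle applies. Profit is surplus minus utility. ∎

### PRELIMINARIES

Write $\operatorname{osc}\varphi=\sup\varphi-\inf\varphi$. Condition (1) gives $\operatorname{osc}g_t\le\max\ell+\delta\sup\operatorname{osc}g_{t+1}$. Hence $\operatorname{osc}g_t\le R:=\max\ell/(1-\delta)$. I normalize every continuation $g_t(h,\cdot)$, $t\ge1$, to vanish at a fixed type.

Under A2, put $d=q^*(\theta)-q$ and $[\varphi]=\min_{m\in\mathbb R}\int|\varphi-m|$. I use four facts.

**(B1) Regularity.** The first two derivatives of $P\varphi$ are bounded by $C[\varphi]$. So the functions $G_x$ are bounded in $\mathcal C^2$, and every $g^M$ is $C$-Lipschitz. For Lebesgue-almost every $\theta$,

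$$\nabla g(\theta)=\nabla G_\theta(\theta)=d(\theta)+\delta\nabla Pg^{M_\theta}(\theta).\tag{4}$$

Also $0\le\Phi\le C\|\lambda\|$, and $\Phi$ is Lipschitz in the state.

**(B2) Mixing.** Condition (1) is linear in $(q_t,g_t)$, so averages of contracts are contracts. The loss is convex in $q$, and $|d|^2/C\le\ell\le C|d|^2$. Let $\tau M$ be the average of $M$, with weight $\tau\in[0,1]$, and a buyout. Up to a constant, $g^{\tau M}=\tau g^M$, and $\ell^{\tau M}\le C\tau^2\ell^M$.

**(B3) Smooth menus.** Suppose $\nabla g$ is $\kappa$-Lipschitz, $\nabla G_\theta(\theta)=\nabla g(\theta)$ for all $\theta$, and all $[g^{M_\theta}]$ are small enough. Then $\nabla^2G_\theta\succeq3\kappa I$, so $G_\theta-g-\kappa|\cdot-\theta|^2$ is convex and stationary at $\theta$. The menu is therefore a contract with slack everywhere.

**(B4) Forgetting.** Since $f$ is bounded below, $\operatorname{osc}P\varphi\le\rho_0\operatorname{osc}\varphi$ for some $\rho_0<1$. Fix $\rho\in(\rho_0,1)$.

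### EXISTENCE OF OPTIMAL CONTRACTS

It suffices to consider $g_0$ in a bounded set. Under A1, the feasible set is then closed in a countable product of compact sets, and profit is continuous.

Under A2, take a maximizing sequence. Strong convexity of the loss makes each $q_t$ Cauchy in $L^2$ of the truthful process. Pass to a subsequence along which every $q_t$ converges almost surely and $g_0$ converges uniformly.

Now proceed recursively over histories. At $(h,\theta)$, refine the subsequence chosen at $h$ so that $(q_t(h,\theta),g_{t+1}(h,\theta,\cdot))$ converges. These pairs lie in a compact metric space by (B1). The refinement can be made Borel: at stage $j$, keep the first ball in a fixed finite cover of radius $1/j$ that contains infinitely many remaining terms, then diagonalize. The limits satisfy (1) everywhere and participation, and they attain the supremum of profit. ∎

### PROOF OF LEMMA 2

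*A supergradient.* Let $\mathcal B$ be the Banach space of bounded Borel maps $\theta\mapsto H_\theta\in\mathcal C^2(\Theta)$, with the sup norm. Let $\mathcal V(H)$ be the supremum of

$$\langle\lambda,\tilde g\rangle-\int\ell_{\tilde x_\theta}(\theta)\,d\pi$$

over Borel menus $\tilde x$ and functions $\tilde g$ such that $\tilde G_\theta+H_\theta-\tilde g$ is minimized at $\theta$ for every $\theta$.

The function $\mathcal V$ is concave, never equals $+\infty$, and has $\mathcal V(0)=\operatorname{val}(M)$. It is bounded below near $0$: take $\tilde g=0$ and the allocation $q^*(\theta)+\nabla H_\theta(\theta)$, followed by a buyout. So there is $\mathcal L\in\mathcal B^*$ with $\mathcal V(H)\le\mathcal V(0)+\mathcal L(H)$ for all $H$. This has three consequences.

(i) If each $H_\theta$ is minimized at $\theta$, then $\mathcal L(H)\ge0$, because $M$ remains feasible.

(ii) For any Borel menu $\tilde x$ and Borel set $E$,

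$$\mathcal L\big((G-\tilde G)1_E\big)\ge\int_E\big(\ell_{x_\theta}(\theta)-\ell_{\tilde x_\theta}(\theta)\big)\,d\pi.$$

To see this, use $\tilde x$ on $E$ and $x$ elsewhere, keep $g$, and take $H=(G-\tilde G)1_E$.

(iii) For $\tilde M$ and $B$ as in (c),

$$\mathcal L\big(G-\tilde G+\kappa1_B|\cdot-\theta|^2\big)\le\langle\lambda,g-\tilde g\rangle.$$

To see this, use the menu $x$ with $\tilde g$, and take $H=\tilde G-G-\kappa1_B|\cdot-\theta|^2$.

*Removing the singular part.* The set function $\nu(E)=\sup\{\mathcal L(H1_E):\|H\|\le1\}$ is bounded, nonnegative and finitely additive. The Yosida–Hewitt (1952) and Lebesgue decompositions give $\nu=m\,d\pi+\nu^s$, where $m\in L^1(\pi)$ and $m,\nu^s\ge0$. They also give Borel sets $E_k$ with $\pi(E_k)+\nu^s(\Theta\setminus E_k)\to0$.

Since $\nu(E_j\triangle E_k)\to0$, the limit $\mathcal L^s(H)=\lim_k\mathcal L(H1_{E_k})$ exists. The remainder $\mathcal L^a=\mathcal L-\mathcal L^s$ satisfies $|\mathcal L^a(H)|\le\int\|H_\theta\|\,m\,d\pi$. The space $\mathcal C^2$ is separable, so applying Radon–Nikodym on a countable dense set gives

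$$\mathcal L^a(H)=\int L_\theta H_\theta\,d\pi,\qquad\|L_\theta\|\le m(\theta).$$

*Conclusion.* Multiply $H$ in (i) by $1_{E\setminus E_k}$ and let $k\to\infty$. Since $E$ is arbitrary, $L_\theta H_\theta\ge0$ almost everywhere. Apply this to $H_\theta=\pm1$, to $H_\theta=|\cdot-\theta|^2$, and to

$$H_\theta=\tfrac12\|\nabla^2\varphi\|\,|\cdot-\theta|^2\pm\big(\varphi-\varphi(\theta)-\nabla\varphi(\theta)\cdot(\cdot-\theta)\big)$$

for a countable dense set of $\varphi$. This gives (a).

Likewise, apply (ii) on $E\setminus E_k$ to constant menus. Use a countable set of offers whose pairs $(G_x,\ell_x)$ are dense among all such pairs in $\mathcal C^2\times\mathcal C^0$. This gives (b).

Finally, (i) and (ii) applied on $E_k$ show that $\mathcal L^s$ is nonnegative on the argument of (iii). Dropping it gives (2). Adding $\int(\ell^{\tilde M}-\ell^M)\,d\pi$ to both sides gives (3). ∎

I record two consequences. Let $x^*_\theta$ be the allocation $q^*(\theta)$ followed by a buyout, and let $j(\theta)=\Delta_\theta(x^*_\theta)+\kappa a(\theta)$. Apply (b) to the allocation $q^*(\theta)-d$ followed by a buyout. This gives $\Delta_\theta(x_\theta^*)\ge b\cdot d-C|d|^2$ for all $d$ in a fixed ball, so $j\ge\min(|b|,|b|^2)/C$. By (a),

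$$\|\lambda_\theta-b\cdot\nabla_\theta f(\cdot|\theta)\|\le Ca,\qquad\|\lambda_\theta\|\le C(\sqrt j+j).\tag{5}$$

Taking $\tilde M$ to be a buyout in (3) gives

$$\int j\,d\pi\le\operatorname{val}(M),\qquad\int\|\lambda_\theta\|\,d\pi\le C\big(\sqrt{\operatorname{val}(M)}+\operatorname{val}(M)\big).\tag{6}$$

### PROOF OF LEMMA 3

Let $\mathcal E_0$ be the set of buyouts. Let $\mathcal E_{k+1}$ be the set of contracts whose continuations all lie in $\mathcal E_k$. Let $\Phi_k$ be the supremum of $\operatorname{val}$ over $\mathcal E_k$, which is Lipschitz in the state. Put $N_k=\Phi-\Phi_k\ge0$, so that $N_0=\Phi$.

If $\tilde M\in\mathcal E_{k+1}$, then $\Delta_\theta(\tilde x_\theta)\ge\delta N_k(\theta,\lambda_\theta)$. So (3) gives

$$\delta\,\mathcal TN_k\le N_{k+1}.\tag{7}$$

Next I claim that every contract $M$ has some $M'\in\mathcal E_k$ with $\operatorname{osc}(g^{M'}-g^M)\le R(\delta\rho)^k$. This is clear for $k=0$. Assume it for $k$.

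Given $\eta>0$, choose finitely many types $\theta_i$ such that the functions $\bar G_i=G_{\theta_i}-G_{\theta_i}(\theta_i)+g(\theta_i)$ satisfy $g\le\min_i\bar G_i\le g+\eta$. This is possible by (1) and (B1). Replace the continuation in each of these offers by its approximation in $\mathcal E_k$. By (B4), the resulting functions $\bar G_i'$ can be shifted by constants so that

$$0\le\bar G'_i-\bar G_i\le\delta\rho_0R(\delta\rho)^k.$$

Let $g'=\min_i\bar G_i'$ and assign each type a minimizing offer. This is a contract in $\mathcal E_{k+1}$, and it proves the claim when $\eta$ is small.

Losses are bounded, so the claim gives $N_k\le C(\delta\rho)^k\|\lambda\|+C$. Put $n_k=\delta^{-k}N_k$. By (6) and (7),

$$\mathcal T\|\lambda\|\le C_1(1+n_0),\qquad\mathcal Tn_k\le n_{k+1},\qquad n_k\le C_2\rho^k\|\lambda\|+C_2\delta^{-k}.$$

Choose $\gamma_1\in(\rho,1)$ and $k\ge1$ with $C_1C_2\rho^k\le\gamma_1^{k+1}$. Define

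$$W=\|\lambda\|+C_1\sum_{i=0}^{k-1}\gamma_1^{-i-1}n_i.$$

Then

$$\mathcal TW\le C_1+\gamma_1(W-\|\lambda\|)+C_1\gamma_1^{-k}n_k\le\gamma_1W+C.$$

The bound $W\le C\|\lambda\|$ follows from $N_i\le\Phi\le C\|\lambda\|$. ∎

### PROOF OF LEMMA 4

For small $\eta>0$, let $\bar g=\max g-\eta$ and $B=\{g>\bar g\}$. Let $\tilde g=\min(g,\bar g)$. Offer $x^*_\theta$ on $B$ and $x_\theta$ elsewhere.

For $\theta\notin B$ we have $\tilde g(y)-\tilde g(\theta)\le g(y)-g(\theta)$. For $\theta\in B$ we have $\tilde g(y)-\tilde g(\theta)\le0$. So this is a contract with slack on $B$.

Since $L_\theta(G_\theta-G_{x^*_\theta})\ge\Delta_\theta(x^*_\theta)$, inequality (2) gives

$$\int_Bj\,d\pi\le\langle\lambda,(g-\bar g)^+\rangle\le CA\eta\,\pi(B).$$

The last step uses the lower bound on $f$. Hence $j\le2CA\eta$ on at least half of $B$. Because $g$ is Lipschitz and $\Theta$ is convex, $\pi(B)\ge\eta^n/C$. By (5), a small enough $\eta$ proves the lemma. ∎

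### PROOF OF LEMMA 5

Let $r=\|\lambda\|$. If $r=0$, then $\lambda_\theta=0$ almost everywhere by (6). So take $r>0$ small. Define

$$\Lambda(y)=\int_y^{\max\Theta}\lambda,\qquad K\psi(\theta)=-\int\partial_\theta F(y|\theta)\,\psi(y)\,dy.$$

Integration by parts gives $\langle\lambda,\varphi\rangle=\int\Lambda\varphi'$ and $(P\varphi)'=K\varphi'$.

By A3, the operator $K$ is positive. By (B1) and (B4), $K^i1=(P^i\,\mathrm{id})'$ has $\mathcal C^1$ norm at most $C\rho_0^i$ for $i\ge1$, where we may take $\rho_0>0$. So $v=\sum_{i\ge0}\rho^{-i}K^i1$ is continuously differentiable, with $v\ge1$ and $Kv\le\rho v$.

**Step 1: The scale of the problem.** Let $\omega=\omega(r)$ be the supremum of $\Phi$ over all states of norm at most $r$, and let $\Gamma=\omega/r$. I claim that, for all $A\ge1$, all contracts $M$ and all $z$,

$$\omega(Ar)\le CA^2\omega,\qquad r[g^M]\le\omega+P_z\ell^M,\qquad\Gamma\ge r/C,\qquad\lim_{r\to0}\Gamma=0.\tag{8}$$

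The first claim follows from (B2) with $\tau=1/(CA)$. The second holds because $r[g]$ is the supremum of $\langle\lambda',g\rangle$ over $\lambda'$ with integral zero and $\|\lambda'\|\le r$. For the third, apply the second to the contract with $d$ equal to a small constant times $r$, followed by a buyout.

For the last claim, a contract with nonnegative value has $P_z\ell^M\le Cr$, so $\mathbb E|d_t|\le C\sqrt{r\delta^{-t}}$. Iterate (4) $N$ times, using $-\partial_\theta F\le Cf$ for the first $N$ terms and $K^N1\le C$ for the remainder. This gives $\int|g'|\le C_N\sqrt r+C\delta^N$. The value is at most $Cr\int|g'|$, and $N$ is arbitrary.

**Step 2: The pointwise relaxation.** A *pair* $e=(d,M')$ defines, at each $\theta$, the offer $(q^*(\theta)-d,M')$. Its slope and its loss at $\theta$ are

$$\xi_e(\theta)=d+\delta(Pg^{M'})'(\theta),\qquad\ell_e(\theta)=\ell(\theta,q^*(\theta)-d)+\delta P_\theta\ell^{M'}.$$

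Let $\Psi(\theta,\beta)=\sup_e[\beta\xi_e(\theta)-\ell_e(\theta)]$, over pairs feasible at $\theta$. Put $\beta(\theta)=\Lambda(\theta)/f(\theta|z)$. This function and its Lipschitz constant are bounded by $Cr$. By (4),

$$\Phi(z,\lambda)\le\int\Psi(\theta,\beta(\theta))\,d\pi.\tag{9}$$

For $|\beta|\le Cr$, the supremum defining $\Psi$ splits into a term in $d$ and a term in $M'$. Both may be taken nonnegative, which forces $|d|\le Cr$. With $\lambda'=\beta\,\partial_\theta f(\cdot|\theta)$, it also forces

$$P_\theta\ell^{M'}\le\langle2\lambda',g^{M'}\rangle-P_\theta\ell^{M'}\le C\omega.$$

So we may restrict attention to *small* pairs, meaning those with $|d|\le C_0r$ and $\int\ell^{M'}\le C_0\omega$ for a fixed $C_0$. Small pairs are feasible at every $\theta$. By (8) and (B1), they satisfy

$$[g^{M'}]+\|\xi_e\|+\operatorname{Lip}\xi_e\le C\Gamma,\qquad\|\ell_e\|+\operatorname{Lip}\ell_e\le C\omega.\tag{10}$$

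It follows that $\beta\xi_e-\ell_e$ is $C\omega$-Lipschitz in $\theta$. So is the supremum $\Psi(\theta,\beta(\theta))$.

**Step 3: One pair with a large slope everywhere.** Apply (9) at a state of norm at most $r$ whose value is at least $\omega/2$. This gives a small pair $e$ and a type at which $|\xi_e|\ge\Gamma/C$. Suppose the sign is positive. The negative case is the same with the signs of $\xi$, $b$ and $\sigma$ reversed in Step 5.

By (10), $\xi_e\ge\Gamma/C$ on an interval of length $1/C$, for a larger $C$. Let $\chi$ be the tent function of height one on this interval. By (B3), the menu $\chi(\theta)e$ is a contract $M^\circ$ with $(g^{M^\circ})'=\chi\xi_e$.

Let $e^\circ=(0,M^\circ)$. It satisfies (10). Since $-\partial_\theta F$ is continuous and positive for interior $y$, there is a constant $\kappa_1>0$ such that

$$\xi_{e^\circ}(\theta)=\delta K(\chi\xi_e)(\theta)\ge\kappa_1\Gamma\quad\text{for all }\theta.$$

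For $\tau\in(0,1)$, the pair $\tau e^\circ$ has slope at least $\kappa_1\tau\Gamma$ and loss at most $C\tau^2\omega$.

**Step 4: A smooth, nearly optimal menu.** Fix $\tau\in(0,1)$. Constants $C$ will not depend on $\tau$, although how small $r$ must be will.

Take an evenly spaced grid $\theta_i$ with mesh of order $\tau^2$, and its piecewise linear partition of unity $\chi_i$. Choose small pairs $e_i$ that attain $\Psi(\theta_i,\beta(\theta_i))$ to within $\tau^2\omega$. Let $\hat e_\theta=\sum_i\chi_i(\theta)e_i$. Write $\hat\xi(\theta)$, $\hat\ell(\theta)$ and $\hat G_\theta$ for the slope, the loss and the function $G$ of this offer at $\theta$. By Step 2 and convexity of the loss,

$$\int\Lambda\hat\xi-\int\hat\ell\,d\pi\ge\Phi(z,\lambda)-C\tau^2\omega,\qquad\operatorname{Lip}\hat\xi\le C\Gamma/\tau^2.\tag{11}$$

**Step 5: Bounding $|b|$.** Let $h(\theta)=\Delta_\theta(\hat e_\theta)+\kappa a\ge0$. By Lemma 2(b), every pair $e$ satisfies

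$$\Delta_\theta(\hat e_\theta)\ge L_\theta(G_e-\hat G_\theta)-\ell_e+\hat\ell.$$

Take $e$ to be the efficient offer $x^*_\theta$ or $\tau e^\circ$. In both cases $|(G_e-\hat G_\theta)''|\le C\Gamma\le\kappa$. Put $m=\kappa_1\tau\Gamma/3$. Lemma 2(a) then gives

$$h\ge-b\hat\xi,\qquad\text{and}\qquad h\ge b(3m-\hat\xi)-C\tau^2\omega\ \text{ if }b>0.\tag{12}$$

Define $\sigma(\theta)$ to be $-1$ where $\hat\xi\le m$, to be $1$ where $\hat\xi\ge2m$, and to be affine in $\hat\xi$ between. Let $\eta=m/(2\max v)$. I claim

$$h+\eta\sigma vb\ge\eta v|b|-C\tau^2\omega.\tag{13}$$

If $\sigma b=|b|$, this follows from $h\ge0$. If $b<0$ and $\sigma>-1$, then $\hat\xi>m$, so (12) gives $h\ge m|b|\ge2\eta v|b|$. If $b>0$ and $\sigma<1$, then $\hat\xi<2m$, so (12) gives $h\ge2\eta vb-C\tau^2\omega$. This proves (13).

Now change the menu $\hat e_\theta$ by subtracting $\eta\sigma v$ from its current $d$. The new slope $\hat\xi-\eta\sigma v$ has Lipschitz constant at most $C\Gamma/\tau^2$. For small $r$, (B3) makes this a contract with slack everywhere and with $\tilde g'=\hat\xi-\eta\sigma v$.

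Apply (2) to this contract, and add $\int(\hat\ell-\ell^M)\,d\pi$ to both sides. By (11),

$$\int(h+\eta\sigma vb)\,d\pi\le C\tau^2\omega+\eta\int|\Lambda|v.$$

Combine this with (13) and divide by $\eta$. Since $\omega/\eta\le Cr/\tau$,

$$\int v|b|\,d\pi\le\int|\Lambda|v+C\tau r.\tag{14}$$

**Step 6: Conclusion.** Let $Y=\int|\Lambda|v+\varepsilon\|\lambda\|$. By (5), the function $\Lambda$ that corresponds to $\lambda_\theta$ is within $Ca$ of $-b\,\partial_\theta F(\cdot|\theta)$. Since $Kv\le\rho v$ and $v\ge1$,

$$Y(\lambda_\theta)\le(\rho+C\varepsilon)\,v(\theta)|b|+Ca.$$

Fix $\varepsilon>0$ with $\rho'=\rho+C\varepsilon<1$. By (6), $\int a\,d\pi\le C\Gamma r$. With (14) and $r\le Y/\varepsilon$, this gives

$$\mathcal TY\le\big(\rho'+C(\tau+\Gamma)/\varepsilon\big)Y.$$

Choose $\tau$ small, and then $r_0$ small. ∎

### PROOF OF THEOREM 2

Let $U=\min(1,Y/r_0)$ and $Z=U+\varepsilon W$, for a new $\varepsilon>0$. Choose $A$ so that $\mathcal TW\le\frac{1+\gamma_1}2W$ whenever $W>A$. By Lemma 4, there is $p>0$ such that, whenever $W\le A$, the next state has $Y\le r_0/2$ with probability at least $p$. There are three cases.

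1. If $Y\le r_0$, then $\mathcal TU\le\gamma_2U$ and $\mathcal TW\le C\,\mathcal TY\le CU$. So $\mathcal TZ\le(\gamma_2+C\varepsilon)Z$.
2. If $Y>r_0$ and $W\le A$, then $Z=1+\varepsilon W$ and $\mathcal TZ\le1-p/2+C\varepsilon+\gamma_1\varepsilon W$.
3. If $Y>r_0$ and $W>A$, then $Z=1+\varepsilon W$ and $\mathcal TZ\le1+\frac{1+\gamma_1}2\varepsilon W$.

Fix $\varepsilon$ small enough. Then there is $\gamma<1$ with $\mathcal TZ\le\gamma Z$ in all three cases.

A solution at state $(z,\lambda)$ has nonnegative value. Its date-0 expected loss is therefore at most $C\|\lambda\|\le C_*Z$ for a constant $C_*$. Almost every continuation is a solution at the next state. By induction on $t$, every solution at every state has date-$t$ expected loss at most $C_*\gamma^tZ(z,\lambda)$.

Finally, the seller can shift $g_0$ by a constant. So an optimal contract maximizes, over all contracts,

$$\min_\nu\Big\{\int(g^M-\ell^M)\,d\pi_0-\int(g^M-S)\,d\nu\Big\},$$

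where $\nu$ ranges over probabilities on the support of $\pi_0$. The expression is concave in $M$, and it is affine and continuous in $\nu$ on a weak\* compact convex set. By Fan's (1953) minimax theorem, the infimum over $\nu$ and the supremum over $M$ can be exchanged, and the infimum is attained. Hence the optimal contract solves problem $(\pi_0,\pi_0-\nu)$ for some $\nu$, with value at most $2R$.

Lemma 2 and (6) give $\int Z(\theta,\lambda_\theta)\,d\pi_0\le C$. Hence $\mathbb E[\ell(\theta_t,q_t)]\le C\gamma^t$. The bounds are summable, so $q_t-q^*(\theta_t)\to0$ almost surely by (B2). ∎

### PROOF OF PROPOSITION 1

Let $\mathbb E_\pm$ condition on $\sigma_0=\pm1$, and let $w_\pm$ and $S_\pm$ be the corresponding date-0 values. A buyer with $\sigma_0=1$ can report the opposite sign in every period. These reports have the same law as the truthful reports under $\sigma_0=-1$. Hence

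$$w_+\ge w_--2\epsilon\sum_t\delta^t\mathbb E_-[\sigma_tq_t],\qquad w_-\ge0.\tag{15}$$

Profit is therefore at most

$$\frac12\sum_t\delta^t\Big(\mathbb E_+\big[\theta_tq_t-q_t^2/2\big]+\mathbb E_-\big[(\theta_t+2\epsilon\sigma_t)q_t-q_t^2/2\big]\Big).$$

The almost surely unique maximizer is $q_t=\theta_t$ when $\sigma_0=1$, and $q_t=m_t+3\epsilon\sigma_t$ when $\sigma_0=-1$. Its expected loss is $\epsilon^2$ at every date. It remains to attain the bound.

Offer two plans. The first is a buyout at price $S_-+6\epsilon^2/(1-\delta)$. The second has an upfront fee of $S_--2\epsilon^2/(1-\delta)$. Under the second plan, the buyer announces $\hat m_t\in\{2,3\}$ at each date and buys $\hat m_t+3\epsilon\hat\sigma_t$ at cost. The sign $\hat\sigma_t$ starts from $\hat\sigma_{-1}=-1$ and flips whenever $\hat m_t=3$.

Under the second plan the buyer minimizes the discounted loss. After any history, honest announcements lose $2\epsilon^2$ per period if $\hat\sigma$ agrees with $\sigma$, and $8\epsilon^2$ per period otherwise. Their total loss is at most $8\epsilon^2/(1-\delta)\le0.08$. A false announcement loses at least $(1-4\epsilon)^2/2\ge0.18$ at once. So honesty is optimal.

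The type with $\sigma_0=-1$ gets zero from the second plan and less from the first. Direct computation gives $S_+-S_-=(4-\delta)\epsilon$. So the type with $\sigma_0=1$ gets $(4-\delta)\epsilon-0.6\epsilon>0$ from either plan, and may be assigned the buyout. That type's play under the second plan is exactly the deviation used in (15). Both inequalities in (15) thus bind, and the bound is attained. ∎

### PROOF OF THEOREM 3

The proof of Theorem 2 uses A3 only through Lemma 5. It suffices to prove the conclusion of that lemma under A4. Let $r=\|\lambda\|$ and $\mu=\delta\alpha^2$, and define

$$\|\varphi\|_z^2=\int|\nabla\varphi|^2f(y|z)\,dy,\qquad D(z,\lambda)=\sup_{\varphi\in H^1(\Theta)}\Big\{\langle\lambda,\varphi\rangle-\tfrac12\|\varphi\|_z^2\Big\}.$$

*Upper bound.* By A4 and Cauchy–Schwarz, $|\nabla P\varphi(\theta)|\le\alpha\|\varphi\|_\theta$. So (4) gives

$$|\nabla g(\theta)|^2\le\frac{|d(\theta)|^2}{1-\mu}+\delta\,\|g^{M_\theta}\|_\theta^2.$$

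Integrate and iterate, using $\ell=|d|^2/2$. The result is $(1-\mu)\|g^M\|_z^2\le2P_z\ell^M$. Hence $(1-\mu)\Phi\le D$. The Poincaré inequality gives $D\le Cr^2$.

*Lower bound.* The function $D$ is homogeneous of degree two in $\lambda$. It is jointly continuous in $z$ and in $\lambda$ for the norm dual to $H^1$. By Rellich's theorem, the set $\{\|\lambda\|\le1\}$ is precompact in that norm. Smooth functions are dense in $H^1$. So for any tolerance, a finite set of smooth $\varphi$ attains $D$ to within that tolerance at all states of norm at most one.

For each such $\varphi$ and small $r$, take $g=r\varphi$ and $d=r\nabla\varphi$, followed by a buyout. By (B3) this is a contract in $\mathcal E_1$. Hence $\Phi_1\ge D-o(r^2)$, uniformly over states.

*Conclusion.* By (7) and the two bounds,

$$\delta\,\mathcal T\Phi\le\Phi-\Phi_1\le\mu\Phi+o(r^2).$$

So $\mathcal T\sqrt\Phi\le\alpha\sqrt\Phi+o(r)$ by Jensen's inequality. By (6), $\mathcal T\|\lambda\|\le C\sqrt\Phi$ for $r\le1$. Let $Y=\sqrt\Phi+\varepsilon\|\lambda\|$, with $\alpha+C\varepsilon<1$. Then $\varepsilon r\le Y\le Cr$, and $\mathcal TY\le(\alpha+C\varepsilon+o(1))Y$ as $r\to0$. ∎
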